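# The porous medium equation on arbitrary manifolds: asymptotic classification, optimal smoothing and entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the large-time behaviour in $L^1$ of the porous medium equation on every complete Riemannian manifold. Two solutions merge if and only if their data have the same integrals against all bounded harmonic functions, and in general we compute the limit of their distance. This gives explicit profiles for all integrable data on hyperbolic space and on manifolds with $\mathrm{Ric}\ge0$ and Euclidean volume growth. We also determine the optimal $L^1$–$L^\infty$ smoothing function of every noncompact manifold, up to constants depending only on the exponent. On regular coverings of closed manifolds, Vázquez's logarithmic decay law holds exactly when the Liouville property fails, and its sharp constant is given by the entropy of Brownian motion.

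## 1. Introduction

Let $M$ be a complete connected Riemannian manifold without boundary. Let $d\mu=\rho\,d\mathrm{vol}$ with $\rho>0$ smooth, and let $\Delta=\rho^{-1}\operatorname{div}(\rho\nabla)$. We study
$$u_t=\Delta u^m,\qquad u(0)=f\in L^1(M),\tag{1.1}$$
where $m>1$ and $u^m=|u|^{m-1}u$. We write $u(t)=S_tf$ and
$$\alpha=\frac1{m-1},\qquad\text{so that}\qquad m\alpha=\alpha+1.$$
We call $M$ *Liouville* if every bounded harmonic function on it is constant.

### Previous results

**Asymptotics.** In $\mathbb R^n$, every solution converges in $L^1$ to the Barenblatt solution with the same mass (Friedman–Kamin [FK]; see [V1] for general data). On hyperbolic space $\mathbb H^n$, Vázquez [V2] constructed the fundamental solution and found its large-time profile, which is radial. Grillo, Muratori and Vázquez obtained two-sided bounds for compactly supported data under power-type negative curvature [GMV1], and separable asymptotics under superquadratic curvature [GMV2].

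We know of no $L^1$ classification on general manifolds. Even for conservation of mass, the recent theorem of Sürig [S2], specialized to (1.1), assumes volume growth at most $e^{Cr^2}$. For the linear heat equation, see [GPZ, V3, CGM].

**Decay.** Vázquez's sharp bound on $\mathbb H^n$ is
$$\|S_tf\|_\infty\le C\Big(\frac{\log t}{t}\Big)^{\alpha}\qquad(\|f\|_1\le1,\ t\ge2).\tag{1.2}$$
Grillo and Muratori [GM] proved it on all Cartan–Hadamard manifolds with a spectral gap. They also gave sufficient conditions for other powers of $\log t$, and for the absolute bound $Ct^{-\alpha}$. Further sufficient conditions are in [AT, BE, GMoP, GSS, S1]. Equivalences with Sobolev-type inequalities are known for power rates [GMP, BE].

### New results

For $f\in L^1$ put
$$[f]=\sup\Big\{\int fh\,d\mu:\ \Delta h=0,\ |h|\le1\Big\}.$$

**Theorem A (classification).** *On every complete $M$, and for all $f,g\in L^1(M)$ of arbitrary sign,*
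$$\lim_{t\to\infty}\|S_tf-S_tg\|_1=[f-g].$$
*In particular, $M$ is Liouville if and only if any two solutions with the same mass merge in $L^1$.*

There is no assumption on curvature, volume growth, parabolicity or stochastic completeness. In this generality the statement is false for the heat equation, which can lose mass. By Yau's Liouville theorem [Y], mass is the only asymptotic invariant on every manifold with $\mathrm{Ric}\ge0$.

Theorem A leads to explicit profiles. Let $\mathcal B_c(t,r)$ be the Barenblatt solution in $\mathbb R^n$ of mass $c$, with $\mathcal B_{-c}=-\mathcal B_c$. On $\mathbb H^n$, $n\ge2$, put $\nu=n-1$, use geodesic polar coordinates $x=(r,\xi)$, and define
$$W_c(t,r)=\operatorname{sgn}(c)\left(\frac{\big(\log(|c|t^\alpha/\kappa)-\nu r\big)^+}{m\nu^2t}\right)^{\alpha},\qquad \kappa=\frac{|\mathbb S^{n-1}|\,\Gamma(\alpha+1)}{2^\nu\nu\,(m\nu^2)^\alpha},$$
with $W_0=0$. Let $P(x,\xi)=\big((1-|x|^2)/|x-\xi|^2\big)^\nu$ be the Poisson kernel of the ball model.

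**Theorem B (profiles).** *Let $\mu=\mathrm{vol}$ and $f\in L^1(M)$.*

*(a) If $\dim M=n$, $\mathrm{Ric}\ge0$, and the asymptotic volume ratio $\theta$ is positive, then for any $o\in M$*
$$\big\|S_tf-\mathcal B_c(t,d(o,\cdot))\big\|_1\to0,\qquad c=\theta^{-1}\int f\,d\mu.$$

*(b) If $M=\mathbb H^n$ and $F(\xi)=\int P(x,\xi)f(x)\,d\mu(x)$, then*
$$\int_{\mathbb H^n}\big|S_tf(r,\xi)-W_{F(\xi)}(t,r)\big|\,d\mu\to0.$$

Thus the $L^1$ profile on $\mathbb H^n$ is not radial in general. It is Vázquez's wave, displaced in the direction $\xi$ by $\nu^{-1}\log|F(\xi)|$.

Now let $M$ be noncompact. For a precompact open set $\Omega$, let $G_\Omega$ be the inverse of $-\Delta$ with Dirichlet conditions. Then $E_\Omega=G_\Omega1$ is the mean exit time from $\Omega$ of the diffusion $X_s$ generated by $\Delta$. Define
$$T(v)=\sup_{\mu(\Omega)\le v}\|E_\Omega\|_\infty,\qquad \Psi(t)=\sup_{v>0}\Big(v^{m-1}+\frac t{T(v)}\Big)^{-\alpha},\qquad \mathcal N(t)=\sup_{\|f\|_1\le1}\|S_tf\|_\infty.$$
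Infinite values are allowed.

**Theorem C (optimal smoothing).** *On every noncompact $M$ and for all $t>0$,*
$$m^{-\alpha}\,\Psi(t)\le\mathcal N(t)\le(2^{m-1}+2\alpha)^\alpha\,\Psi(t).$$
*In particular, for $a\ge0$, one has $t\,\mathcal N(t)^{m-1}=O((\log t)^a)$ as $t\to\infty$ if and only if $T(v)=O((\log v)^a)$ as $v\to\infty$.*

The cases $a=1$, $a>1$ and $a=0$ give necessary and sufficient conditions for the three decay laws of [GM]. The proof of Theorem C does not use completeness, so it also covers the two-weight equation of [GM] with smooth weights.

Finally, let $p_s(x,y)$ be the heat kernel. Suppose $M$ is a regular Riemannian covering of a closed manifold, with $\mu=\mathrm{vol}$. Kaimanovich [K] (see also [L]) proved that there is a constant $\mathfrak h\in[0,\infty)$, the *entropy*, such that for almost every starting point $o$,
$$-\tfrac1s\log p_s(o,X_s)\to\mathfrak h\quad\text{almost surely.}\tag{1.3}$$
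Moreover, $\mathfrak h=0$ if and only if $M$ is Liouville.

**Theorem D (entropy law).** *Let $M$ be a noncompact regular Riemannian covering of a closed manifold. Let $u=S_tf$, where $0\le f\in L^1$ and $f\not\equiv0$. Then $\|u(t)\|_\infty\asymp\Psi(t)$ for large $t$, and*
$$\lim_{t\to\infty}\frac{t\,\|u(t)\|_\infty^{m-1}}{\log t}=\frac1{m(m-1)\,\mathfrak h}\in(0,\infty].$$
*If $\mathfrak h>0$, then $t\,u(t,\cdot)^{m-1}/\log t$ converges to the same constant in $L^\infty_{\rm loc}$. The bound (1.2) holds if and only if $M$ is not Liouville.*

There are non-Liouville coverings with solvable deck group [LS], and these have no spectral gap [Br]. So (1.2) does not require a gap. When there is a gap, Corollary 6.2 gives the best asymptotic constant in the main theorem of [GM].

### Ideas used

Theorem A is a nonlinear analogue of Derriennic's zero–two law for Markov chains [D], and the Hahn–Banach step comes from that linear theory. The equation for potentials goes back to Pierre [P]. Kim and McCann [KM] compared potentials with those of time-shifted Barenblatt solutions for Euclidean fast diffusion. Harmonic conservation laws were used in exterior domains in [BQV].

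Our main observation concerns data that differ by the Laplacian of a small test function. On any manifold, their potentials are interlaced by a fixed time shift. The Bénilan–Crandall monotonicity [BC] turns this interlacing into a pointwise comparison of the solutions.

## 2. Preliminaries

Put $\mathcal X=L^1\cap L^\infty$ and $\mathcal D=\{w\in H^1_0(M):\Delta w\in L^2\}$. Differential inequalities are distributional, and other inequalities hold almost everywhere.

We recall the standard construction of $S_t$ (see [V1, Ch. 10]). For $f\in\mathcal X$ and $\lambda>0$ there is a unique $a=J_\lambda f\in\mathcal X$ with
$$a^m\in\mathcal D,\qquad a-\lambda\Delta a^m=f.$$
It satisfies $\|a\|_p\le\|f\|_p$ for all $p\in[1,\infty]$. It is obtained by convex minimization on precompact domains and exhaustion.

If $a,b\in\mathcal X$, $a^m,b^m\in H_0^1$ and $r\in L^1$, then
$$a-b-\lambda\Delta(a^m-b^m)\le r\quad\Longrightarrow\quad\|(a-b)^+\|_1\le\|r^+\|_1.\tag{2.1}$$
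To see this, test with $\min\{1,(a^m-b^m)^+/\varepsilon\}$ and let $\varepsilon\to0$.

By the Crandall–Liggett theorem [CL], $J_\lambda^{\lceil t/\lambda\rceil}f\to S_tf$ in $L^1$ as $\lambda\to0$, locally uniformly in $t$. The semigroup extends to $L^1$ by continuity. Its orbits are the usual weak energy solutions and their $L^1$ limits, as in [GM]. We use four properties.

**(P1)** $S_t$ is odd, order preserving, contractive in $L^1$ and strongly continuous in $t$. It does not increase any $L^p$ norm.

**(P2)** For $c>0$, $S_t(cf)=cS_{c^{m-1}t}f$. Hence, if $f\ge0$, then $t^\alpha S_tf$ is nondecreasing in $t$ [BC].

**(P3)** If $f\in\mathcal X$, then $\int_s^tu^m\in\mathcal D$ and $\Delta\int_s^tu^m=u(t)-u(s)$. This follows by summing the resolvent equations, because $\Delta$ is closed.

**(P4)** Let $z\in C^1([0,\infty);L^1)$, with $z(t)\in\mathcal X$ and $z(t)^m\in H_0^1$. If $z_t\le\Delta z^m$ for every $t$, then $z(t)\le S_tz(0)$. The same holds with both inequalities reversed.

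For (P4), put $z_k=z(k\lambda)$. Then $z_k-\lambda\Delta z_k^m\le z_{k-1}+r_k$, where $\|r_k\|_1=o(\lambda)$ uniformly on bounded time intervals. Now iterate (2.1).

We also need a maximum principle for one time step.

**Lemma 2.1.** *Let $\Omega\subseteq M$ be open, $Z\in H^1_0(\Omega)$, $a,b\in L^2(\Omega)$ and $\lambda>0$. If $-\Delta Z\le a-b$ and $Z\le\lambda(b^m-a^m)$ in $\Omega$, then $Z\le0$.*

*Proof.* We have $0\le\int|\nabla Z^+|^2\le\int(a-b)Z^+$, and $a<b$ wherever $Z>0$. ∎

## 3. Proof of Theorem A

### Conservation laws

**Lemma 3.1.** *If $h$ is bounded and harmonic, then $\int hS_tf=\int hf$ for all $f\in L^1$. In particular, mass is conserved on every complete manifold.*

*Proof.* It suffices to prove that $\int h\Delta w=0$ when $w=a^m$, $a=J_\lambda f$ and $f\in\mathcal X$. Note that $w$ is bounded and $\Delta w\in L^1$.

Testing $-\Delta w$ with $\operatorname{sgn}(w)\big((|w|+\varepsilon)^{1-1/m}-\varepsilon^{1-1/m}\big)$ gives
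$$\Big(1-\frac1m\Big)\int(|w|+\varepsilon)^{-1/m}|\nabla w|^2\le\|w\|_\infty^{1-1/m}\|\Delta w\|_1.$$
The function $\psi=|w|^{1-1/(2m)}=|a|^{m-1/2}$ is in $L^2$. Letting $\varepsilon\to0$ therefore shows that $\psi\in H_0^1$. Caccioppoli's inequality for $h$ gives $\|\psi\nabla h\|_2\le2\|h\|_\infty\|\nabla\psi\|_2$. Since $|a|^{1/2}\in L^2$, both
$$|\nabla w|=\tfrac{2m}{2m-1}|a|^{1/2}|\nabla\psi|\qquad\text{and}\qquad|w\nabla h|=|a|^{1/2}\psi|\nabla h|$$
are integrable.

By completeness there are compactly supported Lipschitz cutoffs $\chi_R\uparrow1$ with $|\nabla\chi_R|\le1/R$. Then
$$\int\chi_Rh\,\Delta w=\int(w\nabla h-h\nabla w)\cdot\nabla\chi_R\to0.\qquad∎$$

It follows that
$$[f-g]=[S_tf-S_tg]\le\|S_tf-S_tg\|_1.\tag{3.1}$$
By (P1), the limit $\ell(f,g)=\lim_{t\to\infty}\|S_tf-S_tg\|_1$ exists. It is a pseudometric, and $\ell(f,g)\le\|f-g\|_1$. We must prove that $\ell(f,g)\le[f-g]$. In the rest of this section, $u=S_tf$ and $\tilde u=S_tg$.

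### Comparison of potentials

**Lemma 3.2.** *Let $f,g\in\mathcal X$ and $g-f=\Delta\Phi$, where $\Phi\in\mathcal D$ and $\Phi\le0$. Then $\Phi+\int_0^t(\tilde u^m-u^m)\le0$ for all $t$.*

*Proof.* Put $u_k=J_\lambda^kf$, $\tilde u_k=J_\lambda^kg$ and $\Phi_k=\Phi+\lambda\sum_{j=1}^k(\tilde u_j^m-u_j^m)$. Then $-\Delta\Phi_k=u_k-\tilde u_k$. If $\Phi_{k-1}\le0$, then $\Phi_k\le\lambda(\tilde u_k^m-u_k^m)$, so $\Phi_k\le0$ by Lemma 2.1. Use induction and let $\lambda\to0$. ∎

### Step 1. Interlacing

Suppose that $0\le f,g\in\mathcal X$, that $g-f=\Delta\phi$ with $\phi\in C_c^\infty$, and that
$$|\phi|\le\int_0^1u^m,\qquad|\phi|\le\int_0^1\tilde u^m.\tag{3.2}$$
We show that $\ell(f,g)=0$.

Put $U(t)=\int_0^tu^m$ and $\tilde U(t)=\phi+\int_0^t\tilde u^m$. By (P3),
$$u=f+\Delta U,\qquad\tilde u=f+\Delta\tilde U.$$
By (3.2), $\tilde U(0)\le U(1)$ and $U(0)\le\tilde U(1)$. Apply Lemma 3.2 to the pairs of data $(u(1),g)$ and $(\tilde u(1),f)$. This gives
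$$\tilde U(t)\le U(t+1),\qquad U(t)\le\tilde U(t+1)\qquad(t\ge0).$$

Let $t\ge2$, $L=\sqrt t$ and $t'=t+L+1$. Then
$$\int_t^{t+L}\tilde u^m=\tilde U(t+L)-\tilde U(t)\le U(t')-U(t-1)=\int_{t-1}^{t'}u^m.$$
By (P2), we have $\tilde u(s)\ge(t/t')^\alpha\tilde u(t)$ in the first integral, and $u(s)\le(t'/(t-1))^\alpha u(t')$ in the last. Hence
$$\tilde u(t)\le\Theta\,u(t'),\qquad\Theta=\Big(1+\frac2L\Big)^{1/m}\Big(\frac{t'^2}{t(t-1)}\Big)^\alpha=1+O(t^{-1/2}).$$
Also $u(t)\le\Theta u(t')$, by (P2). The functions $u(t)$, $\tilde u(t)$ and $u(t')$ all have mass $\|f\|_1$. Therefore
$$\|u(t)-\tilde u(t)\|_1\le\int\big(2\Theta u(t')-u(t)-\tilde u(t)\big)=2(\Theta-1)\|f\|_1\to0.$$

### Step 2. Removing condition (3.2)

Let $0\le f,g\in\mathcal X$ and $g-f=\Delta\phi$, with $\phi\in C_c^\infty$ arbitrary. Choose $0\le\chi\in C_c^\infty$ equal to $1$ on $\operatorname{supp}\phi$. Put $b=\varepsilon\chi^k$, where $k(m-1)\ge2$.

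Then $\Delta b^m\ge-Cb$ for some $C>0$, so $e^{-Ct}b$ is a subsolution. By (P4),
$$\int_0^1(S_tb)^m\,dt\ge e^{-Cm}\varepsilon^m\quad\text{on }\operatorname{supp}\phi.$$
Choose an integer $N$ with $\|\phi\|_\infty/N\le e^{-Cm}\varepsilon^m$, and put
$$f_j=b+(1-j/N)f+(j/N)g,\qquad0\le j\le N.$$
Then $f_j\ge b$ and $f_{j+1}-f_j=\Delta(\phi/N)$, so Step 1 applies to each consecutive pair. Thus $\ell(f+b,g+b)=0$, and $\ell(f,g)\le2\|b\|_1$. Letting $\varepsilon\to0$ gives $\ell(f,g)=0$.

### Step 3. Nonnegative data

By Weyl's lemma, the annihilator of $\Delta C_c^\infty$ in $L^\infty$ is the space of bounded harmonic functions. The Hahn–Banach theorem therefore gives
$$[g-f]=\inf_{\phi\in C_c^\infty}\|g-f-\Delta\phi\|_1.$$

Let $0\le f,g\in\mathcal X$ and $r=g-f-\Delta\phi$. The nonnegative data $f+r^+$ and $g+r^-$ differ by $\Delta\phi$. By Step 2,
$$\ell(f,g)\le\|r^+\|_1+\|r^-\|_1=\|r\|_1.$$
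Taking the infimum over $\phi$, and using density, proves Theorem A for all nonnegative $f,g\in L^1$.

### Step 4. Data of arbitrary sign

Put $D(f)=\|f\|_1-[f]$. This functional is nonnegative and $2$-Lipschitz on $L^1$. We claim that
$$D(f-g)\le D(f^+-g^+)+D(g^--f^-)+D(f^+-f^-)+D(g^+-g^-).\tag{3.3}$$

For $0\le a,b\in L^1$, define
$$Q(a,b)=\inf\Big\{\int a(1-q)+\int bq:\ \Delta q=0,\ 0\le q\le1\Big\}.$$
The substitution $h=2q-1$ shows that $D(f)=2Q(f^+,f^-)$. The function $Q$ is symmetric and nondecreasing in each variable.

It is also subadditive in each variable. Indeed, given admissible $q_1,q_2$, Perron's method gives a harmonic $q$ between the subharmonic function $\max(q_1,q_2)$ and the superharmonic function $\min(1,q_1+q_2)$. Testing with this $q$ yields $Q(a_1+a_2,b)\le Q(a_1,b)+Q(a_2,b)$.

Write $f-g=y+z$, where $y=f^+-g^+$ and $z=g^--f^-$. Then
$$\tfrac12D(f-g)\le Q(y^+,y^-)+Q(z^+,z^-)+Q(y^+,z^-)+Q(z^+,y^-).$$
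Since $y^+\le f^+$, $z^-\le f^-$, $z^+\le g^-$ and $y^-\le g^+$, this proves (3.3).

The norm $\|u(t)\|_1$ is nonincreasing. Given $\varepsilon>0$, choose $s$ such that $\|u(s)\|_1$ is within $\varepsilon$ of its limit, and likewise for $\tilde u$. For $t\ge s$, the nonnegative solutions $u_\pm(t)=S_{t-s}(u(s)^\pm)$ satisfy $u_\pm(t)\ge u(t)^\pm$. Hence
$$\sum_\pm\|u_\pm(t)-u(t)^\pm\|_1=\|u(s)\|_1-\|u(t)\|_1\le\varepsilon,$$
and the same holds for $\tilde u$.

By Step 3 and (3.1), $D$ tends to zero along the difference of any two nonnegative solutions. Applying (3.3) to $u(t)$ and $\tilde u(t)$ therefore gives $\limsup_{t\to\infty} D(u(t)-\tilde u(t))\le16\varepsilon$. Since $\varepsilon$ is arbitrary, (3.1) yields $\ell(f,g)=[f-g]$.

Finally, if $M$ is Liouville, then $[f-g]=|\int(f-g)|$. Otherwise, a nonconstant bounded harmonic function separates two nonnegative data of equal mass. ∎

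## 4. Proof of Theorem B

**(a)** The case $c=0$ follows from Theorem A and Yau's theorem. By oddness we may assume $c>0$.

Put $r=d(o,\cdot)$, $z=\mathcal B_c(t,r)$ and $\gamma=1/(n(m-1)+2)$. The Barenblatt formula gives $\nabla z^m=-\frac\gamma t\,z\,r\nabla r$. Laplacian comparison gives $\operatorname{div}(r\nabla r)\le n$ in distributions. Since $0\le z\in W^{1,1}$, we obtain
$$\Delta z^m\ge-\tfrac\gamma t(r\partial_rz+nz)=z_t.$$
By (P4), $z(t)\le S_{t-s}z(s)$ for $t\ge s>0$. Self-similarity and the layer-cake formula give $\int z(t)\to\theta c=\int f$.

Compare both $S_tf$ and $z(t)$ with $S_{t-s}z(s)$. Theorem A and mass conservation give
$$\limsup_{t\to\infty}\|S_tf-z(t)\|_1\le2\Big|\int f-\int z(s)\Big|.$$
Now let $s\to\infty$.

**(b)** Let $\sigma$ be normalized measure on $\mathbb S^{n-1}$. The Poisson integral is an isometry from $L^\infty(\sigma)$ onto the bounded harmonic functions, and it solves the Dirichlet problem for continuous boundary data. Hence $[f]=\|F\|_{L^1(\sigma)}$.

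*Boundary limits.* Every continuous function on the closed ball is the sum of a bounded harmonic function and a function vanishing on the sphere. Lemma 3.1 and (1.2) therefore imply
$$(S_tf)\,\mu\rightharpoonup F\sigma$$
as measures on the closed ball.

Let $g$ have boundary function $\tilde F$. Any weak limit of $|S_tf-S_tg|\,\mu$ dominates $|F-\tilde F|\,\sigma$. By Theorem A it has the same mass. Thus
$$|S_tf-S_tg|\,\mu\rightharpoonup|F-\tilde F|\,\sigma.\tag{4.1}$$

*The waves.* Regard $W_c$ as defined for all $r\in\mathbb R$. Direct computation gives
$$\partial_tW_c=\partial_r^2W_c^m+\nu\,\partial_rW_c^m,\qquad|\mathbb S^{n-1}|\,2^{-\nu}\int_{\mathbb R}W_c\,e^{\nu r}\,dr=c.$$
Since $W_c$ is monotone in $c$ and $\sinh r\le e^r/2$,
$$|\mathbb S^{n-1}|\int_0^\infty|W_c-W_{c'}|\sinh^\nu r\,dr\le|c-c'|.\tag{4.2}$$
Dominated convergence in the moving frame shows that $c_s:=\int W_c(s)\,d\mu\to c$ as $s\to\infty$.

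For $c>0$, $W_c$ is a supersolution on $\mathbb H^n$, because $\partial_rW_c^m\le0$ and $\Delta r=\nu\coth r\ge\nu$. There is no contribution from $r=0$, since $n\ge2$ and $\nabla W_c^m$ is bounded. By (P4), mass conservation and oddness,
$$\|W_c(t)-S_{t-s}W_c(s)\|_1\le|c-c_s|\qquad(t\ge s,\ c\in\mathbb R).$$
The radial datum $W_c(s)$ has the constant boundary function $c_s$. Apply (4.1) from time $s$, and then let $s\to\infty$. This gives
$$|S_tf-W_c(t)|\,\mu\rightharpoonup|F-c|\,\sigma.\tag{4.3}$$

*Localization.* Partition the sphere into finitely many sets $\Sigma_j$ with $\sigma$-null boundaries, and choose constants $c_j$. Use (4.2) and (4.3) on the cone over each $\Sigma_j$. We obtain
$$\limsup_{t\to\infty}\int|S_tf-W_{F(\xi)}|\,d\mu\le2\sum_j\int_{\Sigma_j}|F-c_j|\,d\sigma.$$
The right side can be made arbitrarily small. ∎

## 5. Proof of Theorem C

**Lower bound.** Let $\Omega$ be precompact and open, and extend $E=E_\Omega$ by zero. For $0\le\varphi\in C_c^\infty(M)$, test $-\Delta E=1$ with $((E+\varepsilon)^\alpha-\varepsilon^\alpha)\varphi$. Drop the nonnegative term containing $|\nabla E|^2$ and let $\varepsilon\to0$. This gives
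$$-\Delta E^{\alpha+1}\le(\alpha+1)E^\alpha\quad\text{on }M.\tag{5.1}$$
Consequently $z=(E/(A+mt))^\alpha$ is a subsolution for every $A>0$.

If $\mu(\Omega)\le v$ and $A=v^{m-1}\|E\|_\infty$, then $\|z(0)\|_1\le1$. By (P4),
$$\mathcal N(t)\ge\big(v^{m-1}+mt/\|E\|_\infty\big)^{-\alpha}.$$
Taking the supremum over $\Omega$ and $v$ gives $\mathcal N\ge m^{-\alpha}\Psi$.

**Upper bound.** By comparison and density, we may assume $0\le f\in\mathcal X$ and $\|f\|_1\le1$. Fix $t$, and suppose $N=\|u(t)\|_\infty>0$. Put $w_\delta=\delta^{-1}\int_t^{t+\delta}u^m$. By (P1)–(P3),
$$-\Delta w_\delta=\frac{u(t)-u(t+\delta)}\delta\le\frac\alpha t\,u(t),\qquad w_\delta\to u(t)^m\ \text{ in }L^2\text{ as }\delta\to0.\tag{5.2}$$
The function $w_\delta$ is continuous, because its Laplacian is bounded. Also $\int w_\delta\le N^{m-1}$. So the open set $\Omega=\{w_\delta>N^m/2\}$ has measure at most $v=2/N$, and $\psi=(w_\delta-N^m/2)^+$ belongs to $H_0^1(\Omega)$.

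Suppose $T(v)<\infty$, and exhaust $\Omega$ by precompact open sets $\Omega_j$. By symmetry and interpolation, $\|G_{\Omega_j}\|_{2\to2}\le T(v)$. Hence the Dirichlet integral defines an equivalent norm on $H_0^1(\Omega)$.

In that norm, $G_{\Omega_j}(-\Delta w_\delta)$ is the orthogonal projection of $\psi$ onto $H_0^1(\Omega_j)$, so it converges to $\psi$. By (5.2), $\psi\le\alpha NT(v)/t$. Letting $\delta\to0$ gives $N^m/2\le\alpha NT(v)/t$, that is,
$$t/T(v)\le2\alpha N^{1-m}.$$
This is trivially true if $T(v)=\infty$. Therefore $v^{m-1}+t/T(v)\le(2^{m-1}+2\alpha)N^{1-m}$, which is the upper bound.

The last assertion of the theorem follows from
$$\tfrac12\min\{t^{1/2},T(t^{\alpha/2})\}\le t\,\Psi(t)^{m-1}\le\max\{1,T(t^\alpha)\}.\tag{5.3}$$
For the first inequality take $v=t^{\alpha/2}$. For the second, treat $v\le t^\alpha$ and $v>t^\alpha$ separately. ∎

## 6. Sharp constants and the proof of Theorem D

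### 6.1. A sharp upper bound

Let $P_s$ be the heat semigroup. For $\beta>0$, say that $(H_\beta)$ holds if there is a function $\epsilon(s)\to0$ such that, for large $s$,
$$\|P_sg\|_\infty\le\epsilon(s)\big(\|g\|_\infty+e^{-\beta s}\|g\|_1\big)\qquad(g\in\mathcal X).$$

**Proposition 6.1.** *On any $M$ satisfying $(H_\beta)$,*
$$\limsup_{t\to\infty}\frac{t\,\mathcal N(t)^{m-1}}{\log t}\le\frac1{m(m-1)\beta}.$$

*Proof.* Let $0\le f\in\mathcal X$ with $0<\|f\|_1\le1$. Fix $t$ and $x$, and put $\varphi(s)=P_s(u(t)^m)(x)>0$. Apply $P_s$ to (5.2) and let $\delta\to0$. With Hölder's inequality this gives
$$\varphi'(s)\ge-\frac\alpha t\,P_su(t)(x)\ge-\frac\alpha t\,\varphi(s)^{1/m}.$$
Thus $(\varphi^{1-1/m})'\ge-1/(mt)$. Integrating, we obtain
$$u(t)^{m-1}\le\frac s{mt}+\big(P_s(u(t)^m)\big)^{1-1/m}\qquad(s>0).\tag{6.1}$$

Take $s=(\alpha/\beta)\log t$ and $N=\|u(t)\|_\infty$. Since $\|u(t)^m\|_1\le N^{m-1}$, inequality (6.1) and $(H_\beta)$ give
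$$N^{m-1}\le\frac s{mt}+N^{m-1}\Big[\epsilon(s)\Big(1+\frac1{t^\alpha N}\Big)\Big]^{1-1/m}.$$
Either $tN^{m-1}\le1$, or the bracket is at most $2\epsilon(s)$. In both cases $tN^{m-1}\le(1+o(1))s/m$, uniformly in $f$. ∎

**Corollary 6.2.** *Suppose that $\sup p_1<\infty$ and that the bottom $\Lambda$ of the spectrum of $-\Delta$ is positive. This includes all Cartan–Hadamard manifolds with a spectral gap. Then*
$$\limsup_{t\to\infty}\frac{t\,\mathcal N(t)^{m-1}}{\log t}\le\frac1{4m(m-1)\Lambda}.$$

*Proof.* Differentiating $\|P_sg\|_p^p$ gives the standard bound $\|P_s\|_{p\to p}\le e^{-4\Lambda(p-1)s/p^2}$. Also $P_1:L^p\to L^\infty$ is bounded, and
$$\|g\|_p\le e^{\beta s/p}\big(\|g\|_\infty+e^{-\beta s}\|g\|_1\big).$$
So $(H_\beta)$ holds whenever $\beta<4\Lambda(1-1/p)$. Let $p\to\infty$. ∎

By Theorem D, equality holds on $\mathbb H^n$, where $\mathfrak h=4\Lambda=(n-1)^2$.

### 6.2. A lower barrier for potentials

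If $0\le w\in\mathcal D$ and $\Omega$ is precompact and open, the weak maximum principle gives
$$G_\Omega(-\Delta w)\le w.\tag{6.2}$$

**Lemma 6.3.** *Let $\omega\subseteq\Omega$ be precompact open sets in a noncompact $M$. Let $0\le f\in\mathcal X$ and $A>0$. If*
$$G_\Omega u(t)\ge\frac{E_\omega^{\alpha+1}}{(\alpha+1)(A+mt)^\alpha}\tag{6.3}$$
*holds at $t=0$, then it holds for all $t\ge0$.*

*Proof.* Put $u_k=J_\lambda^kf$. Define $c_k>0$ by $c_0=A^{-\alpha}$ and $c_k+\lambda(\alpha+1)c_k^m=c_{k-1}$. Set
$$z_k=c_kE_\omega^\alpha,\qquad Z_k=\frac{c_kE_\omega^{\alpha+1}}{\alpha+1}-G_\Omega u_k\in H_0^1(\Omega).$$
By (5.1), $-\Delta Z_k\le z_k-u_k$ in $\Omega$. By (6.2), $Z_k\le Z_{k-1}+\lambda(u_k^m-z_k^m)$. Lemma 2.1 and induction give $Z_k\le0$.

As $\lambda\to0$, $c_{\lceil t/\lambda\rceil}$ converges to the solution $(A+mt)^{-\alpha}$ of $c'=-(\alpha+1)c^m$. ∎

### 6.3. Exit times on coverings

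From now on $M$ is as in Theorem D. Fix a point $o$ for which (1.3) holds. Let $K$ be any closed ball centred at $o$ that contains a fundamental domain. Choose concentric open balls with $K\subset B_0\Subset B$. We use three standard facts.

- **Parabolic Harnack inequality.** We have $p_s(x,y)\le Cp_{s'}(o,y)$ for $x\in K$, $y\in M$, $s\ge1$ and $1\le s'-s\le2$.
- **Elliptic Harnack inequality.** If $w\ge0$ and $\Delta w=1$ in $B_0$, then $\sup_Kw\le C(\inf_Kw+1)$.
- **Heat kernel decay.** We have $\sup p_s\le Cs^{-1/2}$ for $s\ge1$. This holds on every noncompact manifold of bounded geometry [CF].

The Markov property gives
$$\|E_\Omega\|_\infty\le\frac s{1-\|P_s1_\Omega\|_\infty}\tag{6.4}$$
whenever the denominator is positive. With heat kernel decay, this shows that $T(v)\le Cv^2$ for $v\ge1$.

**Lemma 6.4.** *Condition $(H_\beta)$ holds for $0<\beta<\mathfrak h$. Moreover, $T(v)/\log v\to1/\mathfrak h\in(0,\infty]$ as $v\to\infty$.*

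*Proof.* Let $\beta<\beta'<\mathfrak h$. For $x\in K$, the parabolic Harnack inequality gives
$$|P_sg(x)|\le C\,\mathbb P_o\big(p_{s+1}(o,X_{s+1})>e^{-\beta's}\big)\|g\|_\infty+Ce^{-\beta's}\|g\|_1.$$
Deck transformations extend this bound to all $x$. The probability tends to zero by (1.3), so $(H_\beta)$ holds. Taking $s=\beta^{-1}\log v$ in (6.4) gives $\limsup T(v)/\log v\le1/\beta$.

Conversely, let $\beta>\mathfrak h$ and $\varepsilon>0$. Consider the open set
$$O_S=B(o,R)\cup\bigcup_{1\le s\le S}\{y:p_s(o,y)>e^{-\beta S}\}.$$
Choose $R$ so that $X$ stays in $B(o,R)$ up to time $1$ with probability at least $1-\varepsilon$. By (1.3) and path continuity, $X$ stays in $O_S$ up to time $S$ with probability at least $1-2\varepsilon$, for large $S$.

For $s\in[k,k+1]$ we have $p_s(o,\cdot)\le Cp_{k+2}(o,\cdot)$. Markov's inequality then gives $\mu(O_S)\le CSe^{\beta S}$. Exhausting $O_S$ by precompact open sets, we get
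$$T(CSe^{\beta S})\ge(1-2\varepsilon)S.$$
Hence $\liminf T(v)/\log v\ge1/\beta$. ∎

**Lemma 6.5.** *For large $v$ there is a precompact open set $\Omega\supseteq B$ with $\mu(\Omega)\le2v$ such that $\tau=\|E_\Omega\|_\infty$ satisfies*
$$T(v)-1\le\tau\le T(2v),\qquad\inf_KE_\Omega=(1-o(1))\,\tau\quad(v\to\infty).$$

*Proof.* Put $v_j=v+j\mu(B)$ for $0\le j\le\lfloor v/\mu(B)\rfloor$. The product of the ratios $T(v_{j+1})/T(v_j)$ is $O(v^2)$, and their number is of order $v$. So one of these ratios is $1+o(1)$.

For that $j$, choose $\Omega_0$ and $x$ with $\mu(\Omega_0)\le v_j$ and $E_{\Omega_0}(x)\ge T(v_j)-1$. After a deck transformation, $x\in K$. Put $\Omega=\Omega_0\cup B$. Then
$$T(v_j)-1\le E_\Omega(x)\le\tau\le T(v_{j+1}).$$
Since $T(v)\to\infty$, we have $\tau-E_\Omega(x)=o(\tau)$. Now apply the elliptic Harnack inequality to $\tau-E_\Omega$. ∎

### 6.4. Proof of Theorem D

All the upper bounds follow from Theorem C, Proposition 6.1, Lemma 6.4 and the scaling in (P2). For the lower bounds, comparison and scaling allow us to assume that $f$ is bounded, has compact support and has mass $1$. Take $K$ large enough to contain its support.

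Let $v,\Omega,\tau$ be as in Lemma 6.5, and fix $\varepsilon\in(0,\frac14]$. Put
$$\eta=\frac{\varepsilon\tau}{2v},\qquad\omega=\{x\in\Omega:G_\Omega f(x)>\eta\},\qquad A=\tau\Big(\frac{2v}\varepsilon\Big)^{m-1}.$$
Then $G_\omega f=(G_\Omega f-\eta)^+$. By symmetry of the Green operators,
$$\int fE_\omega=\int(G_\Omega f-\eta)^+\ge\int fE_\Omega-2v\eta\ge(1-\varepsilon-o(1))\,\tau.\tag{6.5}$$
On $\omega$ we have
$$A^{-\alpha}E_\omega^{\alpha+1}\le A^{-\alpha}\tau^{\alpha+1}=\eta<G_\Omega f.$$
By Lemma 6.3, inequality (6.3) therefore holds for all $t$.

**The supremum norm.** Take $\varepsilon=\frac14$. By (6.5), $\|E_\omega\|_\infty\ge\tau/2$ for $v\ge v_0$, where $v_0$ is large. Since $G_\Omega u(t)\le\tau\|u(t)\|_\infty$, inequality (6.3) gives
$$\|u(t)\|_\infty\ge c\,\big(v^{m-1}+t/T(v)\big)^{-\alpha}\qquad(v\ge v_0).$$
For large $t$, the terms with $v<v_0$ in the definition of $\Psi(t)$ are at most $2^\alpha$ times the term with $v=v_0$. Hence $\|u(t)\|_\infty\ge c\Psi(t)$.

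If $\mathfrak h=0$, then (5.3) and Lemma 6.4 give $t\|u(t)\|_\infty^{m-1}/\log t\to\infty$. In particular, (1.2) fails.

**The sharp constant.** Suppose $\mathfrak h>0$, and put
$$\zeta(t)=\Big(\frac{\alpha\log t}{m\mathfrak h\,t}\Big)^\alpha,\qquad I(t)=\frac t\alpha\,\zeta(t)^m.$$
Then $\int_t^\infty\zeta^m\sim I(t)$ and $I(t/2)\sim2^\alpha I(t)$. The upper bound already proved says that $\|u(t)\|_\infty\le(1+o(1))\zeta(t)$.

Apply (6.2) to $\int_t^{t'}u^m$ and let $t'\to\infty$. By (P3), this gives
$$\int_t^\infty u^m\ge G_\Omega u(t).\tag{6.6}$$

Choose $v=(t/\log^2t)^\alpha$. For fixed $\varepsilon$, Lemmas 6.4 and 6.5 give
$$\tau\sim\frac{\alpha\log t}{\mathfrak h},\qquad A=o(t),\qquad\eta\to0.$$
Since $G_\Omega f\ge G_Bf\ge c>0$ on $B_0$, we have $B_0\subset\omega$ for large $t$. By (6.5), $\inf_K(\tau-E_\omega)\le(\varepsilon+o(1))\tau$. The elliptic Harnack inequality then gives
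$$E_\omega\ge(1-C\varepsilon-o(1))\,\tau\quad\text{on }K,$$
with $C$ independent of $\varepsilon$.

Insert this into (6.3) and (6.6), and note that $\tau^{\alpha+1}/((\alpha+1)(mt)^\alpha)\sim I(t)$. Since $\varepsilon$ is arbitrary, the resulting lower bound matches the upper bound. Thus
$$\int_t^\infty u^m=(1+o(1))\,I(t)\quad\text{uniformly on }K.$$
Subtract this relation at time $t$ from the same relation at time $t/2$, and use (P2):
$$(2^\alpha-1+o(1))\,I(t)=\int_{t/2}^tu^m\le u(t)^m\int_{t/2}^t\Big(\frac ts\Big)^{\alpha+1}ds=(2^\alpha-1)\,\frac t\alpha\,u(t)^m.$$
Therefore $u(t)\ge(1-o(1))\zeta(t)$ uniformly on $K$. Since $K$ can be arbitrarily large, the proof is complete. ∎
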